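\documentclass{article}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\circum}{circ}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\par\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\begin{center}
{\bf\Large Circumference of cyclically 5-edge-connected cubic graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\hrulefill

\begin{abstract}
A graph is cyclically $k$-edge-connected if no two of its cycles can be separated by deleting fewer than $k$ edges. Bondy conjectured that cyclically $4$-edge-connected cubic graphs have cycles of linear length. We prove this with $5$ in place of $4$; no linear bound was known for any fixed cyclic connectivity. We also obtain a linear bound for $5$-connected claw-free graphs. The proof rests on a second theorem: vertices that are pairwise joined by five edge-disjoint paths lie on a common closed trail. Bondy's conjecture itself remains open, but we show that it is equivalent to the same statement with four paths.
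\end{abstract}

\smallskip
{\it $2020$ MSC:} 05C38, 05C40, 05C45

\hrulefill

\vspace{7mm}

Graphs in this paper are finite. Except in claw-free graphs, loops and parallel edges are allowed, and they form cycles of length $1$ and $2$. We write $\circum(G)$ for the maximum length of a cycle in $G$. For $X\subseteq V(G)$, the \textit{cut} $\delta(X)$ is the set of edges between its two \textit{sides} $X$ and $V(G)\setminus X$, and $d(X)=|\delta(X)|$. The graph $G/X$ arises by deleting the edges inside $X$ and identifying the vertices of $X$. A graph is \textit{cyclically $k$-edge-connected} if every cut with a cycle on each side has at least $k$ edges. A set $T$ of vertices is \textit{$k$-edge-connected} if every cut that \textit{separates} $T$ (that is, has vertices of $T$ on both sides) has at least $k$ edges. A \textit{closed trail} is a connected subgraph with all degrees even, possibly a single vertex.

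In planar graphs, the absence of non-trivial $3$-cuts forces long cycles. Gr\"unbaum and Malkevitch \cite{GM} obtained the bound $\frac34n$ for cyclically $4$-edge-connected cubic planar graphs on $n$ vertices. Fabrici, Harant, Mohr, and Schmidt \cite{FHMS} found the sharp bound $\frac23(n+4)$ for essentially $4$-connected triangulations, and the sharp bound for all essentially $4$-connected planar graphs is due to Wigal and Yu \cite{WY} and to Kessler and Schmidt \cite{KS}. Without planarity, the basic problem is the following one, which is also Conjecture~1 of \cite{FHMS}.

\begin{conjecture}[Bondy, see \cite{J}]\label{bondy}
There is $c>0$ such that $\circum(G)\ge cn$ for all cyclically $4$-edge-connected cubic graphs $G$ on $n$ vertices.
\end{conjecture}

The best general lower bound so far has been the one for $3$-connected cubic graphs. Its exponent was raised from $0.694$ (Jackson \cite{J}) to $0.753$ (Bilinski, Jackson, Ma, and Yu \cite{BJMY}, who also treated $3$-connected claw-free graphs) and then to $0.8$ (Liu, Yu, and Zhang \cite{LYZ}). By a construction of Bondy and Simonovits \cite{BS}, it cannot exceed $\log_98$. Maz\'ak \cite{Maz} recently constructed cyclically $5$-edge-connected cubic graphs of circumference $\frac{21}{22}n$, and noted that no linear lower bound was known for any fixed cyclic connectivity. Ma and Zhao \cite{MZ}, building on work of Segal and Verstra\"ete, obtained cycles of linear length by merging many disjoint cycles. Their hypothesis requires separators to grow polynomially with the sets they cut off, which fixed cyclic connectivity does not ensure. Theorem~\ref{main} below gives a linear bound for every cyclic connectivity greater than $4$.

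Conjecture~\ref{bondy} would follow from the conjecture of Thomassen that $4$-connected line graphs are Hamiltonian (see \cite{FJ}). In the other direction, \v Cada, Chiba, Ozeki, Vr\'ana, and Yoshimoto \cite{CCOVY} showed that it implies Thomassen's conjecture for minimum degree at least $5$. A linear bound therefore has to rest on an exact covering theorem. Ours is Theorem~\ref{trail}, whose conclusion follows for $18$-edge-connected sets from the packing theorem for connectors of DeVos, McDonald, and Pivotto \cite{DMP}. Theorem~\ref{equiv} identifies the covering theorem that is equivalent to Conjecture~\ref{bondy}.

We use the following known results. To \textit{split off} edges $su$ and $sv$ is to replace them by an edge $uv$.

\begin{lemma}[Mader \cite{M72,M78}]\label{mader}
{\rm(a)} Every simple graph of average degree at least $4k$ has a $(k+1)$-connected subgraph.

{\rm(b)} Let $s$ be a vertex of degree $2$ or at least $4$ in a connected graph without loops and bridges. Then two edges at $s$ can be split off without changing the maximum number of edge-disjoint paths between any two vertices other than $s$.
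\end{lemma}

In our hypergraphs, hyperedges have size $2$ or $3$ and may be repeated. A \textit{selection} $\pi$ assigns to each hyperedge $e$ a set $\pi(e)\subseteq e$ of size $0$ or $2$. We regard $\pi$ as a graph on all vertices of the hypergraph, whose edges are the selected pairs.

\begin{lemma}[Lov\'asz \cite{Lov}; Frank, Kir\'aly, and Kriesell \cite{FKK}]\label{trees}
Suppose that a hypergraph on $X$ has $2|X|-2$ hyperedges and that each non-empty $Y\subseteq X$ contains at most $2|Y|-2$ of them. Then some selection is the union of two edge-disjoint spanning trees.
\end{lemma}

A set \textit{crosses} a partition if it meets at least two classes. A set $X$ of vertices is \textit{$\pi$-solid} if $\pi$ induces a tree on $X$ and, for every partition $\cR$ of $X$ into at least two classes, some hyperedge $e$ crosses $\cR$ while $\pi(e)$ (possibly empty) lies in one class of $\cR$. The next lemma is the Skeletal Lemma, with which Kaiser and Vr\'ana proved that $5$-connected line graphs of minimum degree at least $6$ are Hamiltonian. It is \cite[Lemma~17]{KV} applied to a maximal acyclic quasigraph, with solidity expressed through \cite[Lemma~6]{KV}.

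\begin{lemma}[Kaiser and Vr\'ana \cite{KV}]\label{skeletal}
Every hypergraph has a selection $\pi$ that is a forest and a partition $\cP$ into $\pi$-solid sets with the following property. After each class is contracted, the hyperedges $e$ for which $e$ crosses $\cP$ and $\pi(e)$ does not form a hypergraph whose incidence graph is a forest.
\end{lemma}

\begin{theorem}\label{main}
There is $c>0$ such that
$$\circum(G)\ge cn$$
for every cyclically $5$-edge-connected cubic graph $G$ on $n$ vertices, and for every $5$-connected claw-free graph $G$ on $n$ vertices.
\end{theorem}

\begin{theorem}\label{trail}
Every $5$-edge-connected set of vertices of a graph lies on a closed trail.
\end{theorem}

\begin{theorem}\label{equiv}
The following statements are equivalent.
\begin{enumerate}
\item[{\rm(a)}] Conjecture~\ref{bondy} holds.
\item[{\rm(b)}] Cyclically $4$-edge-connected cubic graphs on $n$ vertices have circumference $n^{1-o(1)}$.
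\item[{\rm(c)}] Every $4$-edge-connected set of vertices of a graph lies on a closed trail.
\end{enumerate}
\end{theorem}

The constant in Theorem~\ref{main} is explicit but extremely small. We begin with Theorem~\ref{trail}.

\bigskip
\head{Proof of Theorem~\ref{trail}.}

We prescribe the behavior of the trail at one vertex, so that the graph can be split along small cuts. This device comes from the work of Lau \cite{Lau} and of West and Wu \cite{WW} on Steiner trees.

Let $\lambda\in\{4,5\}$, and let $z$ be a vertex of degree $\lambda$ in $G$ without loops. A \textit{pairing} $\sigma$ at $z$ consists of one pair, or two disjoint pairs, of edges at $z$. To form $G^\sigma$, delete the unpaired edges at $z$ and replace $z$ by one new vertex $z_i$ for each pair, incident with the two edges of that pair. A \textit{$\sigma$-trail} is a closed trail of $G^\sigma$ containing the new vertices. A \textit{$\lambda$-instance} is a quadruple $(G,T,z,\sigma)$ in which $T$ is $\lambda$-edge-connected, $z\in T$, and $|T|\ge2$. The vertices of $T$ are its \textit{terminals}, and a \textit{solution} is a $\sigma$-trail containing $T\setminus\{z\}$. Consider the statement
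\begin{equation*}
\text{every $\lambda$-instance has a solution.}\tag{E$_\lambda$}
\end{equation*}
Theorem~\ref{trail} follows from (E$_5$): join a new vertex $z$ to a vertex of the given set by five parallel edges, and pair two of them. The first two claims are general observations.

\begin{claim}\label{glue}
Let $\sigma$ be a pairing at $z$.

{\rm(a)} Let $z\notin X$ and $d(X)=\lambda$, and let $W_1$ be a $\sigma$-trail of $G/X$ through the contracted vertex. Then there is a pairing $\sigma'$ at the contracted vertex of $G/(V(G)\setminus X)$ such that the edges of $W_1$ together with those of any $\sigma'$-trail $W_2$ form a $\sigma$-trail of $G$.

{\rm(b)} If $G-z$ is $2$-edge-connected, then $G$ has a $\sigma$-trail.
\end{claim}

\pf
\textbf{(a)} Since $\lambda\le5$, an Euler tour of $W_1$ visits the contracted vertex once or twice. Cutting it there gives one or two trails. Let $\sigma'$ pair the two end edges of each. Substituting these trails for the new vertices of $W_2$ keeps $W_2$ connected and its degrees even.

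\textbf{(b)} For one pair, join the ends of its edges by a path in $G-z$. For two pairs, every cut of $G^\sigma$ separating $z_1$ from $z_2$ has at least two edges, so we can take two edge-disjoint $z_1$--$z_2$ paths.
\eop

The argument for the next claim is from \cite{KV}.

\begin{claim}\label{parity}
If the vertex set of a hypergraph is $\pi$-solid, then some selection is connected and has all degrees even.
\end{claim}

\pf
Let $\cR_0$ be the partition into singletons. While $\cR_{i-1}$ has at least two classes, take a hyperedge $g_i$ crossing it with $\pi(g_i)$ inside a class, and merge the classes met by $g_i$ to obtain $\cR_i$. The hyperedges $g_1,\dots,g_s$ are distinct.

For $i=s,\dots,0$, we find a connected selection that agrees with $\pi$ on $g_1,\dots,g_i$ and has even degree sum on each class of $\cR_i$. For $i=s$, take $\pi$. When passing from $i$ to $i-1$, either none or two of the classes met by $g_i$ have odd degree sum. Suppose that two do. If $\pi(g_i)=\emptyset$, select a pair of $g_i$ joining them. Otherwise $g_i=\{u,v,w\}$, where $\pi(g_i)=uv$ lies in one of the two classes and $w$ in the other. Replace $uv$ by $uw$ or $vw$. Both choices correct the parities, and at least one preserves connectedness.
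\eop

Suppose that $(G,T,z,\sigma)$ is a $5$-instance without a solution, with $|V(G)|+|E(G)|$ minimum.

\begin{claim}\label{structure}
Every cut of size $5$ separating $T$ has a side consisting of one terminal. Every non-terminal has degree $3$ and is adjacent to three distinct terminals.
\end{claim}

\pf
If both sides of such a cut have at least two vertices, then contracting either side to a terminal gives a smaller instance, and Claim~\ref{glue}(a) yields a solution. This proves the first assertion.

A deletion or splitting that keeps $T$ $5$-edge-connected leaves five non-loop edges at $z$. It gives a smaller instance whose solution lifts to $G$, so no such operation is possible. Hence $G$ is connected and has no loops or bridges, and all non-terminals have degree $3$ by Lemma~\ref{mader}(b). Moreover, every edge lies in a cut of size $5$ separating $T$, so it is incident with a terminal of degree $5$. Finally, if a non-terminal $s$ had two edges to such a terminal $t$, then $d(\{s,t\})\le4$, a contradiction.
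\eop

Let $H$ be the hypergraph on $T$ whose hyperedges are the edges of $G[T]$ and the neighborhoods of the non-terminals. A pair selected from a hyperedge represents an edge of $G$ or a path of length two through the corresponding non-terminal. For $\emptyset\ne X\subsetneq T$, let $h(X)$ be the number of hyperedges meeting both $X$ and $T\setminus X$. Adding to $X$ the non-terminals with at least two neighbors in $X$ gives a cut of size $h(X)$. Thus
\begin{equation}\label{hcut}
h(X)\ge5,\quad\text{with equality only if } |X|\in\{1,|T|-1\}.
\end{equation}
Put $V_0=T\setminus\{z\}$. Recall that any even set of vertices of a tree is the set of odd-degree vertices of some subgraph of that tree.

\begin{claim}\label{sparse}
Every $X\subseteq V_0$ with $|X|\ge2$ contains at most $2|X|-3$ hyperedges of $H$.
\end{claim}

\pf
Take a minimal counterexample $X$ and $2|X|-2$ hyperedges in it. Lemma~\ref{trees} turns them into two spanning trees $P$ and $Q$ on $X$. Contract $X$, together with the non-terminals of these hyperedges, to a terminal. The smaller instance has a solution, and its edges enter the contracted set only at vertices of $X$. Add $P$, and add edges of $Q$ to make all degrees even. This solves the original instance, a contradiction.
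\eop

\head{Counting incidences.}
Let $j\in\{1,2\}$ be the number of pairs in $\sigma$. The five hyperedges containing $z$ correspond to the five edges at $z$. Form $H^\sigma$ by replacing $z$ with the appropriate $z_i$ in the paired hyperedges and removing $z$ from the unpaired ones; a hyperedge reduced to one vertex is discarded. A connected selection of $H^\sigma$ with all degrees even would give a solution.

Apply Lemma~\ref{skeletal} to $H^\sigma$, and let $p=|\cP|$. For a hyperedge $e$ crossing $\cP$, let $r(e)\in\{2,3\}$ be the number of classes it meets, and call $e$ \textit{used} if $\pi(e)$ crosses $\cP$, and \textit{unused} otherwise. Let $a$ be the number of used hyperedges, let $b$ be the sum of $r(e)-1$ over the unused ones, and let $D$ be the sum of $r(e)$ over both kinds. Since $\pi$ is a forest inducing a tree on each class, $a\le p-1$. The lemma also gives $b\le p-1$.

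Suppose that $a=b=p-1$. Then $\pi$ is a spanning tree and the unused hyperedges connect all classes. A partition of $V(H^\sigma)$ either splits a class of $\cP$, in which case the solidity of that class applies, or is a coarsening of $\cP$, in which case an unused hyperedge crosses it unless it has only one class. So $V(H^\sigma)$ is $\pi$-solid, and Claim~\ref{parity} gives a solution. Therefore
\begin{equation}\label{upper}
D\le3a+2b\le5p-7.
\end{equation}

The contribution of a class $X$ to $D$ is the number of hyperedges of $H^\sigma$ meeting both $X$ and its complement. If $X_0=X\cap V_0$ is non-empty, this is at least $h(X_0)-2|X\setminus V_0|$, minus the number of unpaired hyperedges $e\ni z$ with $e\setminus\{z\}\subseteq X_0$. If $X_0$ is empty, it is at least $2$. Compared with $5$ for each class, we thus lose at most $1$ for each unpaired hyperedge and at most $3$ for each new vertex. Hence
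\begin{equation}\label{lower}
D\ge5p-(5-2j)-3j=5p-5-j.
\end{equation}

It follows that $j=2$ and that equality holds throughout \eqref{upper} and \eqref{lower}. By \eqref{upper}, $a=p-1$ and $b=p-2$, used hyperedges meet three classes, and unused ones meet two. By \eqref{lower}, $\{z_1\}$ and $\{z_2\}$ are classes, every other class $X$ has $h(X)=5$, and the unpaired hyperedge $e$ has $e\setminus\{z\}$ inside a class.

As $a=p-1$, some used hyperedge contains $z_1$. It meets two classes in $V_0$, so $V_0$ is not a class. By \eqref{hcut}, all classes are singletons. Consequently, $p=|V_0|+2$, the unpaired hyperedge was discarded, and $V_0$ contains exactly $a+b-4=2|V_0|-3$ hyperedges of $H$.

Choose vertices $u_1,u_2\in V_0$ in the two hyperedges at $z_1$ and $u_3,u_4\in V_0$ in the two at $z_2$, one from each hyperedge. Since a hyperedge at $z_1$ has size $3$, we can take $u_1\ne u_2$. Add the pair $u_1u_2$ to the hyperedges in $V_0$. By Claim~\ref{sparse} and Lemma~\ref{trees}, we obtain edge-disjoint spanning trees $P$ and $Q$ on $V_0$, where $P$ contains the added pair. Replace this pair by the path $u_1z_1u_2$, add the edges $u_3z_2$ and $z_2u_4$, and add edges of $Q$ to make all degrees even. This gives a solution, a contradiction. Thus (E$_5$) and Theorem~\ref{trail} hold.
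\eop

\head{Proof of Theorem~\ref{main}.}

Fix $\lambda\in\{4,5\}$ such that (E$_\lambda$) holds. We prove the theorem with $\lambda$ in place of $5$; the conditional case $\lambda=4$ is needed for Theorem~\ref{equiv}. Put
$$B=2\cdot3^{30},\qquad K=100B^2,\qquad L=4K,\qquad \gamma=4^{-11K}.$$

Let $G$ have minimum degree at least $3$. A vertex is \textit{major} if its degree is at least $\lambda$, and \textit{minor} otherwise. Let $T$ be the set of major vertices. A set of vertices is \textit{rich} if it meets $T$ or contains a cycle, and a cut is \textit{rich} if both sides are. In a subgraph of $G$, these terms refer to the same set $T$ and to the cycles of the subgraph. If $X\ne\emptyset$ induces a forest, then
\begin{equation}\label{forest}
d(X)\ge2+\sum_{v\in X}(\deg v-2).
\end{equation}
Hence $G$ is cyclically $\lambda$-edge-connected if and only if every rich cut has at least $\lambda$ edges. In that case $T$ is $\lambda$-edge-connected.

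A \textit{frame} is a cyclically $\lambda$-edge-connected graph $G$ with minimum degree at least $3$ and at least three vertices, together with a \textit{root} $z$ of degree $\lambda$ such that $V(G)\setminus\{z\}$ is rich. By the condition on rich cuts, a frame has no loop at a vertex of degree at most $\lambda$.

\begin{claim}\label{bridgeless}
If $G$ is a frame with root $z$, then $G-z$ is $2$-edge-connected.
\end{claim}

\pf
Otherwise $V(G-z)$ has a partition into $X$ and $Y$ with at most one edge between them, so $d(X)+d(Y)\le\lambda+2$. One of them, say $X$, is rich, so $d(X)\ge\lambda$. Also $d(Y)\ge3$, either by \eqref{forest} or because $Y$ is rich. This is a contradiction.
\eop

\begin{claim}\label{frame}
Let $G$ be a frame with root $z$ and $n$ minor vertices, and let $\tau=\sum_{t\in T}(\deg t-\lambda+1)$. For every pairing $\sigma$ at $z$, some $\sigma$-trail contains $T\setminus\{z\}$ and at least
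$$f(G)=\gamma n+\tfrac14(5-2\tau)$$
minor vertices.
\end{claim}

\pf
We use induction on $|V(G)|$. Suppose first that $\gamma n\le\tau/12$, so that $f(G)\le\frac5{12}(3-\tau)$. If $\tau\ge3$, then (E$_\lambda$) suffices. Otherwise we need only one minor vertex. If $\tau=1$, use Claims~\ref{bridgeless} and~\ref{glue}(b). If $\tau=2$, then $T=\{z,t\}$, and (E$_\lambda$) gives a $\sigma$-trail through $t$. Should it have no minor vertex, add a cycle of $G-z$ through $t$, which exists by Claim~\ref{bridgeless}. From now on,
\begin{equation}\label{few}
1\le\tau<12\gamma n.
\end{equation}

Call a rich cut \textit{tight} if it has exactly $\lambda$ edges and at least two vertices on each side. Let $J$ be a frame with at most $|V(G)|$ vertices and a tight cut. Contracting the two sides in turn gives smaller frames $J_1$ and $J_2$; when the side containing the root is contracted, the contracted vertex becomes the root. Every minor vertex of $J$ lies in exactly one of them, and together they have two additional major vertices, both of degree $\lambda$. By induction and Claim~\ref{glue}(a), the assertion holds for $J$ with the larger bound
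\begin{equation}\label{surplus}
f(J_1)+f(J_2)=f(J)+\tfrac14.
\end{equation}

We distinguish two cases. In the first, a bounded number of deletions produces a tight cut, and the surplus in \eqref{surplus} pays for them. In the second, a small subgraph carries all the connectivity we need. We attach many disjoint cycles to it and treat each of them as a terminal.

\head{CASE 1.} There is a set $F$ of at most $L$ edges, whose ends all have distance at least $2L$ from $T$, such that $G-F$ has a rich cut with fewer than $\lambda$ edges.

\smallskip
We construct subgraphs $G=G_0\supset G_1\supset\cdots$ with these properties: $G_i$ is a subdivision of a frame $J_i$ with root $z$; it contains all edges at $T$ and all cycles of $G-F$; it misses at least $i$ edges of $F$; and all but at most $2i$ vertices of $G$ are vertices of $J_i$.

Each such $G_i$ contains an edge of $F$, since otherwise the given cut would induce a rich cut of $J_i$ with fewer than $\lambda$ edges. In particular, $i<L$. Suppose that $J_i$ has no tight cut. Let $e$ be an edge of $J_i$ whose path in $G_i$ contains an edge of $F$. This path has at most $2i$ inner vertices, so both ends of $e$ are minor. Delete its edges and inner vertices to obtain $G_{i+1}$. No cycle of $G-F$ is destroyed, since a cycle using one edge of the path uses all of them.

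A rich cut of $J_i$ with exactly $\lambda$ edges has a single major vertex as one side, so it avoids $e$. Thus all rich cuts of $J_i-e$ have at least $\lambda$ edges. This remains true in the graph $J_{i+1}$ obtained by suppressing the at most two vertices of degree $2$. By \eqref{few}, $J_{i+1}$ has at least $n-2L>\lambda$ minor vertices, so $V(J_{i+1})\setminus\{z\}$ is rich by \eqref{forest}. Hence $J_{i+1}$ is a frame.

Consequently, some $J_i$ with $i<L$ has a tight cut. By \eqref{surplus}, it has a $\sigma$-trail through $T\setminus\{z\}$ with at least $f(G)-2L\gamma+\frac14\ge f(G)$ minor vertices. This trail lifts to $G$.

\head{CASE 2.} There is no such set $F$.

\smallskip
Call a vertex \textit{far} if its distance from $T$ exceeds $8K=2L$. If $Z$ is a set of at most $K$ far vertices, then $d(Z)\le L$. Hence all rich cuts of $G-\delta(Z)$ have at least $\lambda$ edges. In particular,
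\begin{equation}\label{girth}
\text{every cycle of far vertices has length greater than $K$.}
\end{equation}

\head{Cells.}
Let $A$ be the set of vertices at distance greater than $10K$ from $T$. The degrees in $T$ sum to at most $5\tau$, and all other degrees are at most $4$. So \eqref{few} gives
\begin{equation}\label{outside}
\sum_{v\notin A}\deg v\le10\tau\cdot3^{10K}\le2^{-15}n.
\end{equation}
Choose a maximal set $S\subseteq A$ with pairwise distances greater than $30$, and let $U\supseteq A$ be the set of vertices within distance $30$ of $S$. All vertices of $U$ have distance greater than $9K$ from $T$. A breadth-first search from $S$ partitions $U$ into trees of depth at most $30$, which we call \textit{cells}; the \textit{center} of a cell is its vertex in $S$. A cell has at most $B$ vertices, so it is an induced tree by \eqref{girth}. It contains the ball of radius $15$ around its center, and thus has at least $2^{15}$ vertices. Hence $|S|\le2^{-15}n$. We show the following.

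\begin{quote}
$(*)$ Let $\cZ$ be a set of cells with union $Z$, and let $E_0$ be a set of edges, each with an end outside $U$. If $|\cZ|+|E_0|<\lambda$, then one component of $G-Z-E_0$ contains $T$ and all cells not in $\cZ$.
\end{quote}

Two rich components would give a rich cut of $G-\delta(Z)$ contained in $E_0$. As $|Z|\le4B\le K$, this is impossible. So there is exactly one rich component, and it contains $T$. Suppose that another component $Y$ contains a cell. Since $Y$ is a tree, at least $|Y|+2$ edge ends at $Y$ belong to deleted edges. At most $8$ of these belong to $E_0$, and at most $16B$ to $\delta(Z)$. Thus $2^{15}\le|Y|\le16B+6$, and at least five edges join $Y$ to $Z$. Two of them go to the same cell. This gives a cycle of length at most $17B+6\le K$ that meets $U$. All its vertices are far, contrary to \eqref{girth}. This proves $(*)$.

\head{A small connecting subgraph.}
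Let $\Gamma$ be the simple graph on the cells in which two cells are adjacent if an edge of $G$ joins them. We take a sparse certificate of its connectivity, in the spirit of \cite{NI}. Let $\Gamma'$ be a minimal spanning subgraph such that the components of $\Gamma'-\cZ$ and $\Gamma-\cZ$ have the same vertex sets whenever $|\cZ|\le4$. An edge in a $6$-connected subgraph of $\Gamma'$ could be deleted. So $\Gamma'$ has fewer than $10|S|$ edges by Lemma~\ref{mader}(a).

Represent each edge of $\Gamma'$ by one edge of $G$ between the two cells. These edges, and all edges with an end outside $U$, are called \textit{links}. By \eqref{outside}, there are at most $11\cdot2^{-15}n$ links. Let $R$ be the subgraph consisting of the vertices outside $U$, the centers, the links, and, for each end of a link that lies in a cell, the path in that cell from this end to the center. Then $R$ meets each cell in a subtree containing the center, and
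$$\sum_{v\in V(R)}\deg_Gv\le\bigl(1+4(1+22\cdot31)\bigr)2^{-15}n<\frac n6.$$
Since $|E(G)|-|V(G)|\ge n/2$, the graph $G-V(R)$ has at least $n/3$ more edges than vertices.

\head{Cycles and spokes.}
The components left in a cell after deleting $V(R)$ are its \textit{twigs}. Each twig is a tree, joined to $R$ by an edge of its cell. Contract all twigs in $G-V(R)$. The resulting graph $M$ has maximum degree at most $4B$, and $|E(M)|-|V(M)|\ge n/3$. Take a maximal family of vertex-disjoint cycles in $M$. Deleting their vertices leaves a forest, so their total length is at least $n/(12B)$.

A cycle of length $k$ in this family lifts to a cycle $C$ of $G$ through the same $k$ twigs. By \eqref{girth}, $kB>K$, so $k>100B$. Number these twigs in cyclic order from $0$. For $i=0,\dots,\lambda-1$, choose one of the twigs numbered $\lceil ik/5\rceil,\dots,\lceil ik/5\rceil+4B$. A cell has at most $B$ twigs, so the chosen twigs can be taken from distinct cells. Any two of them have distance at least $k/5-4B-1\ge k/10$ along the cycle in $M$. For each chosen twig, take a shortest path from $C$ to $R$ within the twig and its joining edge, and call it a \textit{spoke}. Each spoke lies in one cell.

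Let $G^*$ be obtained from the union of $R$, the lifted cycles, and their spokes by contracting each lifted cycle to a vertex of degree $\lambda$. Let $T^*$ consist of $T$ and the contracted vertices. We check that $T^*$ is $\lambda$-edge-connected in $G^*$.

Let $F$ be a set of fewer than $\lambda$ edges of $G^*$, regarded as edges of $G$. Let $E_0$ consist of those with an end outside $U$. For every other edge of $F$, put a cell containing one of its ends into $\cZ$. Then $F$ contains no edge of a cell outside $\cZ$ and no link representing an edge of $\Gamma'-\cZ$. By the choice of $\Gamma'$, the centers of cells adjacent in $\Gamma-\cZ$ are connected in $R-F$. Thus a path in $G-Z-E_0$ yields a walk in $R-F$ if each vertex of $U$ is represented by the center of its cell. By $(*)$, one component of $R-F$ contains $T$ and the centers of all cells outside $\cZ$. Each contracted cycle has a spoke in such a cell, so $T^*$ lies in one component of $G^*-F$.

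By (E$_\lambda$), $G^*$ has a $\sigma$-trail through $T^*\setminus\{z\}$. Restore the contracted cycles one at a time, using both parts of Claim~\ref{glue}. On each cycle, the resulting trail contains a path between the ends of two different spokes, and this path has at least $k/10$ vertices. We obtain a $\sigma$-trail of $G$ through $T\setminus\{z\}$ whose number of minor vertices is at least
$$\frac n{120B}\ge10\gamma n\ge\gamma n+\frac34\ge f(G),$$
where the second inequality uses \eqref{few}. This completes Case~2 and the proof of Claim~\ref{frame}.
\eop

\begin{claim}\label{unrooted}
Every cyclically $\lambda$-edge-connected graph $G$ with minimum degree at least $3$ and $m$ edges has a closed trail $W$ containing $T$ with $\sum_{v\in V(W)}\deg_Gv\ge\frac25\gamma m$.
\end{claim}

\pf
Let $n$ be the number of minor vertices. We may assume that $|V(G)|\ge2$. If $T\ne\emptyset$, let $D$ be the degree sum of $T$, and join a new root $z$ to a major vertex by $\lambda$ parallel edges. This gives a frame with $\tau\le D+2$. Apply Claim~\ref{frame} with one pair and delete the new vertex. The remaining closed trail contains $T$ and at least $\gamma n-D$ minor vertices. Its degree sum is at least $\max\{D,\gamma n\}\ge\frac25\gamma m$, as $2m\le D+4n$.

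Let $T=\emptyset$. If $n\le8$, take any cycle, and if $G$ is $4$-regular, take $W=G$. Otherwise $G$ has a path on a set $X$ of two or three vertices with $2+\sum_{v\in X}(\deg v-2)=\lambda$. By \eqref{forest}, $G-X$ contains a cycle. Hence the path is induced and $d(X)=\lambda$. Also by \eqref{forest}, every acyclic set $Y\supseteq X$ has $d(Y)\ge\lambda$. So $G/X$, rooted at the contracted vertex, is a frame with $\tau=1$. Apply Claim~\ref{frame} with one pair, and close the trail by a path in $X$. The result has at least $\gamma(n-3)+\frac34\ge\gamma n$ vertices, and $m\le2n$.
\eop

\head{Cubic graphs.}
A closed trail in a cubic graph is a cycle or a single vertex. Thus Claim~\ref{unrooted} gives $\circum(G)\ge\frac15\gamma|V(G)|$.

\head{Claw-free graphs.}
By the closure theorem of Ryj\'a\v cek \cite{R}, edges can be added to a claw-free graph, without changing its circumference, so that it becomes the line graph of a simple graph. So let $G$ be the $\lambda$-connected line graph of a connected simple graph $H$. Every cut of $H$ with an edge on each side has at least $\lambda$ edges. If the vertices of a closed trail of $H$ are incident with $k\ge3$ edges, then $\circum(G)\ge k$ (see \cite{HN}). We may therefore assume that each vertex of $H$ misses at least two edges.

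Let $x$ have degree at most $2$ in $H$, and let $v$ be a neighbor of $x$. Let $X$ consist of $v$, $x$, and the neighbors of $v$ of degree $1$. Both $H[X]$ and $H-X$ have an edge, so $d(X)\ge\lambda$. Hence $v$ has at least $\lambda$ neighbors of degree at least $2$.

Delete the vertices of degree $1$ from $H$ and suppress those of degree $2$. The resulting graph $H_0$ has minimum degree at least $3$ and is cyclically $\lambda$-edge-connected, and every neighbor of a removed vertex is major in $H_0$. Lift the closed trail given by Claim~\ref{unrooted} from $H_0$ to $H$. Every edge of $H$ with no end on this trail is an edge of $H_0$, so there are at most $(1-\gamma/5)|E(H_0)|$ such edges. Thus $\circum(G)\ge\frac15\gamma|E(H)|=\frac15\gamma|V(G)|$, and Theorem~\ref{main} holds with $c=\gamma/5$.
\eop

\head{Proof of Theorem~\ref{equiv}.}

Clearly, (a) implies (b). The constructions below are modelled on those for dominating cycles by Fleischner and Kochol \cite{FK} and Ku\v zel \cite{Ku}; the idea of deriving an exact statement from Conjecture~\ref{bondy} is from \cite{CCOVY}.

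Let $z$ and $x$ be vertices of degree $4$ in disjoint graphs $G$ and $G'$. To \textit{insert} $(G,z)$ at $x$, delete $z$ and $x$ and join their loose edge ends bijectively, creating four \textit{junction edges}. Suppose that $z$ and $x$ belong to $4$-edge-connected sets of at least two terminals. Then the remaining terminals form a $4$-edge-connected set, since four edge-disjoint paths from a terminal to $z$ can be concatenated with four from $x$ to a terminal.

\head{(c) implies (a).}
By the proof of Theorem~\ref{main}, it suffices to derive (E$_4$) from (c).

Suppose that a $4$-instance with two pairs has no solution. In the Petersen graph, replace each edge $uv$ of a perfect matching by a new vertex joined to both $u$ and $v$ by double edges. This graph is $4$-edge-connected; let all its vertices be terminals. Insert a copy of the instance at each new vertex, with its pairs on the two double edges. By (c), some closed trail $W$ contains all terminals.

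For each copy, the numbers of edges that $W$ uses from its two double edges have equal parity. If they are even, then $W$ has no $u$--$v$ path through the copy. Indeed, such a path would force $W$ to use all four junction edges, and these edges together with the part of $W$ in the copy would form a solution. So the matching edges with odd parity, together with the non-matching edges used by $W$, form a spanning closed trail of the Petersen graph. This is impossible, as that graph is not Hamiltonian.

Now suppose that a $4$-instance with one pair has no solution. Take non-terminals $s_1,\dots,s_4$ and terminals $z,x,x',y,y'$. Join $z$ to every $s_i$, and join
$$x\text{ to }s_1,s_2,\qquad x'\text{ to }s_3,s_4,\qquad y\text{ to }s_1,s_3,\qquad y'\text{ to }s_2,s_4.$$
Add double edges $xx'$ and $yy'$. The terminals form a $4$-edge-connected set. Insert the instance at each of $x,x',y,y'$, with its pair on the double edge. Let $X$ be the union of the copies at $x$ and $x'$, and let $Y$ be the union of the other two. Pair $zs_1$ with $zs_4$ and $zs_2$ with $zs_3$. We have just shown that this instance has a solution.

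In that solution, each $s_i$ has exactly one edge to $X\cup Y$. So two of the $s_i$ are joined to $X$ and the other two to $Y$. No copy can be entered only through its double edge. Hence the indices for $X$ are not $\{1,2\}$ or $\{3,4\}$, and those for $Y$ are not $\{1,3\}$ or $\{2,4\}$. The indices for $X$ are therefore $\{1,4\}$ or $\{2,3\}$, and the solution is disconnected. This contradiction proves (E$_4$).

\head{(b) implies (c).}
Suppose that (c) fails. Join a new vertex to each vertex of the offending set by four parallel edges. The new vertices form a counterexample in which all terminals have degree $4$. Among such counterexamples, choose $(G,T)$ with $|V(G)|+|E(G)|$ minimum. As in Claim~\ref{structure}, $G$ has no loops and all non-terminals have degree $3$. There is no connected set $X$ of at least two non-terminals with $d(X)\le3$, since it could be contracted. Hence $G$ is cyclically $4$-edge-connected. Any two terminals lie on a closed trail, so $k=|T|-1\ge2$, and $G$ is a frame for $\lambda=4$ with any root $z\in T$.

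Inserting one frame at the root of another gives a cyclically $4$-edge-connected graph. Indeed, by Claim~\ref{bridgeless}, a cut with at most three edges cannot split both parts. So one of its sides lies within one part, and that side is not rich.

Let $G_1=G$, and obtain $G_{i+1}$ by inserting $(G,z)$ at every major vertex of $G_i$. Finally, insert a wheel with four spokes, rooted at its hub, at every major vertex of $G_h$. We get a cyclically $4$-edge-connected cubic graph on $n\ge k^h$ vertices.

A \textit{piece of level $i$} is the set of vertices arising from one major vertex of $G_i$. For $i<h$, it contains $k$ pieces of level $i+1$. A cycle $C$ not contained in a piece misses one of these $k$ subpieces; otherwise, contracting them and the outside of the piece would give a closed trail of $G$ through $T$. At most one piece of each level contains $C$. So the number $N_i$ of pieces of level $i$ met by $C$ satisfies $N_1\le k+1$ and $N_{i+1}\le(k-1)N_i+1$. The length of $C$ is therefore
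$$O(1+N_1+\dots+N_h)=O\bigl((k-\tfrac12)^h\bigr)=O(n^\alpha),\qquad\text{where }\alpha=\log_k(k-\tfrac12)<1.$$
Thus (b) fails, and Theorem~\ref{equiv} is proved.
\eop

\end{document}
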